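\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\CA}{\mathcal A}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\BV}{\mathbf V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}

\title{Cantor systems, symbolic extensions and smooth embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37B10, 37C05 (Primary); 37B40, 37E30 (Secondary)}
\keywords{Cantor systems, smooth realization, symbolic extensions, surface diffeomorphisms, topological entropy}

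\begin{document}

\begin{abstract}
We determine which aperiodic homeomorphisms of the Cantor set occur inside surface diffeomorphisms of finite smoothness. Such a system embeds in a $C^1$ diffeomorphism if and only if its entropy is finite. For $1<r<\infty$, it embeds in a $C^r$ surface diffeomorphism if and only if it is a factor of a subshift. In both cases a single area-preserving diffeomorphism of the torus contains all the systems that obey a given entropy bound. In the first case the derivative can have any modulus of continuity that is not H\"older. It follows that the H\"older condition is the exact threshold for the existence of symbolic extensions on surfaces.
\end{abstract}

\maketitle

\section{Introduction}

A dynamical system \emph{embeds} in a diffeomorphism if it is topologically conjugate to the restriction of that diffeomorphism to a compact invariant set. The topological form of the smooth realization problem asks which systems embed in a diffeomorphism of given smoothness. We study it for aperiodic systems on zero-dimensional spaces, a class that contains all minimal Cantor systems. Hurder \cite{Hu} raised the embedding problem for matchbox manifolds, which include the suspensions of minimal Cantor systems. The related question of which entropy structures are compatible with finite smoothness appears in Boyle's list \cite{Bo}.

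An expansive system in this class is a subshift, so it embeds in a horseshoe. By Krieger's theorem \cite{Kr}, the horseshoe can be chosen in terms of the entropy alone. Without expansiveness there are obstructions. A $C^1$ map of a compact manifold has finite entropy, and a $C^\infty$ map is asymptotically $h$-expansive \cite{Buz}. Between these two conditions lies the existence of a symbolic extension \cite{BFF,BD}. Downarowicz and Newhouse \cite{DN} found $C^1$ surface diffeomorphisms without symbolic extensions, and conjectured that higher smoothness rules this out. For $C^r$ diffeomorphisms with $r>1$, the conjecture was proved by Burguet on surfaces \cite{Bu11,Bu12} and by Burguet and Liao in dimension three \cite{BL}.

Less is known about sufficient conditions. Boro\'nski, Kupka and Oprocha \cite{BKO} embed every minimal Cantor system in a differentiable interval map, which in general cannot be $C^1$. Burguet \cite{Bu17} extends Krieger's theorem to asymptotically expansive systems, by means of an embedding that is in general discontinuous. Lin and Tian \cite{LT} realize entropy functions, rather than systems, by smooth diffeomorphisms. We show here that, in finite smoothness on surfaces, finite entropy and the existence of a symbolic extension are the only obstructions. As in Krieger's theorem, the target depends only on an entropy bound.

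Our coding resembles an idea of Cheriyath and Donoso \cite{CD}. They order a Bratteli diagram so that each block is identified by a short word placed at a cutting point. Two sequences with a common past can then split only at prescribed places, and this lets them count asymptotic components. We use cutting points to control the failure of expansiveness. Whatever identifies a block is written at its cutting points, as one letter of an infinite alphabet. Two orbits that stay close for all time then differ only at cutting points of high level. We turn these letters into near-tangencies of the map
\[
f(t,t')=\bigl(\eps^{-1}F(t)-t',\,t\bigr).
\]
A long message needs many small oscillations of $F$. Smoothness forces their slopes to be small, and small slopes use up hyperbolicity. In class $C^1$ the loss can be made negligible. In class $C^r$ it is proportional to the length of the message, and a symbolic extension keeps the total length under control.

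Several ingredients have earlier sources. Creating entropy by small oscillations along a tangency is the mechanism of \cite{DN}, and small horseshoes were used for a similar purpose in \cite{Mi}. The counting in Section~\ref{sec:ext} is a form of the oracles of Boyle and Downarowicz \cite{BD}, and the dictionaries in Section~\ref{sec:ent} are a standard tool of universal data compression. Taking $\eps$ small is the anti-integrable limit of \cite{AA}. Our elimination of variables is an elementary multiscale analysis in the spirit of \cite{FS}, and our bound on the sum of depths resembles the recurrence conditions of \cite{BC}.

\subsection{Main results}
Write $\T^2=\R^2/\Z^2$. Moduli of continuity are defined in Section~\ref{sec:prelim}; an example that is not H\"older is $\omega(t)=1/\log(1/t)$ near $0$.

\begin{theorem}\label{thm:C1}
Let $h<\infty$, and let $\omega$ be a modulus of continuity that is not H\"older. There is an area-preserving $C^{1,\omega}$ diffeomorphism of $\T^2$ in which every aperiodic zero-dimensional system of entropy at most $h$ embeds.
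\end{theorem}

\begin{theorem}\label{thm:Cr}
Let $h<\infty$ and $1\le r<\infty$. There is an area-preserving $C^r$ diffeomorphism of $\T^2$ in which every aperiodic zero-dimensional system having a symbolic extension of entropy at most $h$ embeds.
\end{theorem}

For example, systems of zero entropy have symbolic extensions of zero entropy \cite{BFF}. Hence one $C^r$ diffeomorphism contains all minimal Cantor systems of zero entropy. Together with the known obstructions, the two theorems give the following characterization.

\begin{corollary}\label{cor:char}
Let $(X,T)$ be an aperiodic zero-dimensional system.
\begin{enumerate}
\item It embeds in a $C^1$ diffeomorphism of a compact manifold if and only if its entropy is finite.
\item For $1<r<\infty$, it embeds in a $C^r$ diffeomorphism of a compact manifold of dimension two or three if and only if it has a symbolic extension.
\end{enumerate}
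In both cases the manifold can be taken to be $\T^2$.
\end{corollary}

In particular, the class of systems in (2) does not depend on $r$. We also find that the regularity assumed in Burguet's theorem cannot be weakened.

\begin{corollary}\label{cor:threshold}
Let $\omega$ be a modulus of continuity. All $C^{1,\omega}$ diffeomorphisms of $\T^2$ have symbolic extensions if and only if $\omega$ is H\"older.
\end{corollary}

Corollary~\ref{cor:structure} describes the entropy structures of compact invariant sets in the same classes. We do not treat $r=\infty$ or systems with periodic points. In dimension at least four we prove nothing about the necessity in Corollary~\ref{cor:char}(2), which is a matter of the conjecture in \cite{DN}.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and states the results that we quote. Section~\ref{sec:signals} codes a system by signals at its cutting points. Section~\ref{sec:geom} builds a map of the torus from any sufficiently small collection of such codes. Section~\ref{sec:ext} proves Theorem~\ref{thm:Cr}, and Section~\ref{sec:ent} proves Theorem~\ref{thm:C1} and the corollaries.

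\section{Preliminaries}\label{sec:prelim}

\subsection{Zero-dimensional systems and subshifts}
A \emph{system} $(X,T)$ is a homeomorphism $T$ of a nonempty compact metric space $X$. It is \emph{aperiodic} if it has no periodic point, and \emph{zero-dimensional} if the clopen sets form a basis of $X$. Logarithms and entropies are taken in base $2$.

Let $\CP$ be a finite clopen partition of $X$. The \emph{$\CP$-name} of a segment $x,Tx,\dots,T^{n-1}x$ is the list of atoms containing these points. If the entropy is at most $h$, then for all large $n$ there are at most $2^{(h+1)n}$ $\CP$-names of length $n$.

A \emph{subshift} is a closed shift-invariant set $Y\subseteq\CA^{\Z}$ with $\CA$ finite. It is a \emph{symbolic extension} of $(X,T)$ if there is a continuous equivariant surjection $\pi\colon Y\to X$. Taking preimages shows that the existence of a symbolic extension passes to subsystems.

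\subsection{Smoothness and symbolic extensions}
A \emph{modulus of continuity} is a continuous, increasing, concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. We normalize $\omega(1)=1$, so that $\omega(t)\ge t$ on $[0,1]$. It is \emph{H\"older} if $\omega(t)=O(t^\alpha)$ as $t\to0$ for some $\alpha>0$. A map is $C^{1,\omega}$ if it is $C^1$ and its derivative has a multiple of $\omega$ as a modulus of continuity. The following known results are needed only for the corollaries.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}
\item A $C^1$ map of a compact manifold has finite entropy \cite[Section 3.2]{KH}.
\item For real $r>1$, a $C^r$ diffeomorphism of a compact manifold of dimension two or three has a symbolic extension \cite{Bu11,Bu12,BL}.
\item There is a zero-dimensional system of finite entropy with no symbolic extension \cite{BFF}.
\end{enumerate}
\end{theorem}

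\subsection{Cutting points}
We need a nested version of the marker lemma of \cite{Kr}.

\begin{lemma}\label{lem:markers}
Let $(X,T)$ be an aperiodic zero-dimensional system. There are clopen sets $X=B_0\supseteq B_1\supseteq\cdots$ such that every orbit visits $B_j$ infinitely often in both directions, with gaps in $[4^j,3\cdot4^j]$.
\end{lemma}

\begin{proof}
Suppose that $B_{j-1}$ is given, and put $N=4^j$. Cover $B_{j-1}$ by clopen subsets $U_1,\dots,U_k$ with $U_i\cap T^nU_i=\emptyset$ for $0<|n|<N$. Set
\[
Z_0=\emptyset,\qquad Z_i=Z_{i-1}\cup\Bigl(U_i\setminus\bigcup_{|n|<N}T^nZ_{i-1}\Bigr),\qquad B_j=Z_k.
\]
Distinct visits to $B_j$ are at least $N$ apart, and every visit to $B_{j-1}$ is at distance less than $N$ from a visit to $B_j$. If $p<q$ are consecutive visits to $B_j$, then $[p+N,q-N]$ contains no visit to $B_{j-1}$. Therefore $q-p\le 2N+3N/4$.
\end{proof}

Fix such a sequence. The \emph{level} of $x$ is $L(x)=\sup\{j\mid x\in B_j\}$, which may be infinite. Points of $B_j$ are the \emph{cutting points} of order $j$. If $x$ and $T^nx$ are consecutive visits to $B_j$, the segment $x,\dots,T^{n-1}x$ is a \emph{$j$-block} of length $n$. Its \emph{endpoints} are $x$ and $T^nx$, its \emph{interior points} are $Tx,\dots,T^{n-1}x$, and its \emph{pattern} is the list of the levels of the interior points. Since $3\cdot4^j<4^{j+1}$,
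\begin{equation}\label{eq:endpoint}
\text{every $j$-block has an endpoint of level exactly $j$.}
\end{equation}

\section{Signals at cutting points}\label{sec:signals}

From now on $h\ge0$ is a fixed integer and $\kappa=6(h+1)$.

\subsection{Words and diagrams}
A \emph{letter} is a pair of integers $a=(j,w)$ with $j\ge0$ and $1\le w\le2^{\kappa4^j}$. We call $j$ its \emph{level} and $w$ its \emph{signal}, and we call $a$ \emph{blank} if $w=1$. Its \emph{depth} $D(a)$ is the least integer $\ell\ge j/2$ such that $w\le2^{\kappa4^\ell}$. Thus
\[
\lceil j/2\rceil\le D(a)\le j,
\]
with equality on the left for blank letters. There are at most $(\ell+1)2^{\kappa4^\ell}\le2^{(\kappa+1)4^\ell}$ letters of depth $\ell$.

The \emph{size} $n(v)$ of a word $v$ is its number of letters plus one. The only word of \emph{rank} $0$ is the empty word. A word has rank $j+1$ if its size lies in $[4^{j+1},3\cdot4^{j+1}]$ and it has the form
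\begin{equation}\label{eq:word}
v=v_1a_1v_2\cdots a_{m-1}v_m,
\end{equation}
where the $v_i$ have rank $j$ and the $a_i$ are letters of level $j$. Necessarily $m\ge2$. For $i\le j$, the letters of level at least $i$ cut a word of rank $j$ into words of rank $i$, called its \emph{$i$-constituents}. The \emph{pattern} of a word is the list of the levels of its letters.

\begin{lemma}\label{lem:patterns}
A word $v$ of rank $j$ has at most $n(v)4^{-i}$ $i$-constituents for $i\le j$, and fewer than $n(v)4^{-i}$ letters of level at least $i$ for every $i$. The words of rank $j$ have at most $2^{4\cdot4^j}$ different patterns.
\end{lemma}

\begin{proof}
The sizes of the $i$-constituents are at least $4^i$ and add up to $n(v)$. This gives the first assertion, which implies that the levels in $v$ have sum at most $n(v)/3$. Writing level $i$ as $1^i0$, we encode the pattern by a binary word of length less than $4n(v)/3\le4\cdot4^j$.
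\end{proof}

\begin{definition}
A \emph{diagram} is a sequence $\BV=(V_j)_{j\ge0}$, where $V_j$ is a nonempty set of words of rank $j$ that contains the $j$-constituents of all words of $V_{j+1}$. For $E\ge\kappa+1$, it has \emph{Property $(P_E)$} if $\#V_j\le2^{E4^j}$ for all $j$.
\end{definition}

Sending the word \eqref{eq:word} to the list $v_1,\dots,v_m$ defines a morphism $V_{j+1}^*\to V_j^*$. In this way $\BV$ is an ordered Bratteli diagram.

\subsection{Codings}

\begin{definition}
A \emph{coding} of an aperiodic zero-dimensional system $(X,T)$ consists of sets $B_j$ as in Lemma~\ref{lem:markers} and a map $s$ on $X$ such that:
\begin{enumerate}
\item $s(x)$ is a letter of level $L(x)$ if $L(x)<\infty$, and $s(x)=\infty$ otherwise;
\item $s$ is locally constant on each $X\setminus B_j$;
\item the sequence $(s(T^nx))_{n\in\Z}$ determines $x$.
\end{enumerate}
The \emph{word of a $j$-block} is the list of values of $s$ at its interior points. It has rank $j$, and its size is the length of the block. We say that $(X,T)$ is \emph{coded by $\BV$} if it has a coding in which, for every $j$, the words of all $j$-blocks lie in $V_j$.
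\end{definition}

All our codings come from one construction. Suppose that $(X,T)$ has entropy at most $h$, and fix the sets $B_j$. Take a refining sequence of clopen partitions $\CP_0=\{X\},\CP_1,\dots$ with diameters tending to zero. Choose $0=j_0<j_1<\cdots$ so that
\begin{equation}\label{eq:names}
\text{for $n\ge4^{j_k}$ there are at most $2^{(h+1)n}$ $\CP_k$-names of length $n$.}
\end{equation}
The \emph{type} of a $j_k$-block is its pattern together with its $\CP_k$-name. For $k\ge1$, its \emph{coarse type} is its pattern together with its $\CP_{k-1}$-name. Number the types with a given coarse type by $1,2,\dots$, in any order. The number of the type of a block $b$ is its \emph{index} $\ind(b)$. By \eqref{eq:names} it is at most $2^{3(h+1)4^{j_k}}$.

Fix an injection $(p,q)\mapsto\langle p,q\rangle$ from pairs of positive integers to positive integers with $\langle p,q\rangle\le\max(p,q)^2$. If $L(x)=j_k$ with $k\ge1$, put
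\[
s(x)=\bigl(j_k,\langle\ind(b^-),\ind(b^+)\rangle\bigr),
\]
where $b^-$ and $b^+$ are the $j_k$-blocks having $x$ as right and left endpoint. This is a letter by the choice of $\kappa$. At the other points of finite level let $s(x)$ be blank, and at points of infinite level put $s(x)=\infty$.

\begin{lemma}\label{lem:standard}
This defines a coding, which we call a \emph{standard coding}. If $j_k<j\le j_{k+1}$, then the word of a $j$-block is determined by its pattern and its $\CP_k$-name.
\end{lemma}

\begin{proof}
Conditions (1) and (2) are immediate. The sequence $(s(T^nx))_n$ gives the positions and patterns of all blocks in the orbit of $x$. Suppose that it determines the $\CP_{k-1}$-atom of every $T^nx$. It then gives the coarse type of every $j_k$-block, and by \eqref{eq:endpoint} it also gives the index. So it determines the $\CP_k$-atom of every $T^nx$, and (3) follows by induction.

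For the last assertion, an interior point with a nonblank letter has level $j_i$ for some $i\le k$. The two $j_i$-blocks adjacent to it lie inside the given block, so their types are determined by its pattern and $\CP_k$-name.
\end{proof}

\section{Torus maps associated with a diagram}\label{sec:geom}

In this section $\BV$ is a diagram with Property $(P_E)$.

\subsection{A tree of intervals}
Put
\begin{equation}\label{eq:delta}
\delta_j=2^{-4E(4^j-1)}.
\end{equation}
A \emph{context of height $j$} is a pair $\nu=(v,v')\in V_j\times V_j$. For $j\ge1$, its \emph{parent} consists of the last $(j-1)$-constituent of $v$ and the first $(j-1)$-constituent of $v'$. The contexts form a tree, whose root is the pair of empty words.

We attach a closed interval $I_\nu$ of length $\delta_j$ to each context $\nu$ of height $j$, starting with $[0,1]$ at the root. Inside $I_\nu$ we place the following closed intervals of length $\delta_{j+1}$:
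\begin{itemize}
\item the interval $I_{\nu'}$, for each child $\nu'$ of $\nu$;
\item an interval $J_{\nu,a}$, called a \emph{lap}, for each letter $a$ of depth $j$.
\end{itemize}
We require their concentric doubles to be pairwise disjoint and contained in $I_\nu$. There is room, because their number is at most $2^{8E4^j}+2^{E4^j}\le2^{9E4^j}$, whereas $\delta_j/\delta_{j+1}=2^{12E4^j}$. All laps are pairwise disjoint, and a point that lies in an interval $I_\nu$ of every height lies in no lap. Let $z_{\nu,a}$ be the midpoint of $J_{\nu,a}$.

\begin{definition}\label{def:admissible}
A nonincreasing sequence $(\sigma_j)_{j\ge0}$ in $(0,1]$ is \emph{admissible} for $\BV$ if there is $K\ge1$ such that the numbers $\lambda_j=\log(2/\sigma_j)$ satisfy
\[
\lambda_j\le K4^j\qquad\text{and}\qquad\sum_{a\text{ in }v}\lambda_{D(a)}\le K\,n(v)
\]
for all $j$ and all $v\in V_j$. Letters are counted with multiplicity.
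\end{definition}

Fix an admissible sequence and put
\[
\gamma_j=\sigma_j\delta_{j+1}/16,\qquad \eps=2^{-3K-32E-6}.
\]
Then $\gamma_{j+1}\le\gamma_j/2$ and $2^{-(K+16E+3)4^j}\le\gamma_j\le\sigma_j/16$. Since $n(v)\ge4^j$ for $v\in V_j$, we get
\begin{equation}\label{eq:budget}
\eps^{n(v)}\prod_{a\text{ in }v}\frac{2}{\sigma_{D(a)}}\le(2^K\eps)^{n(v)}\le\gamma_j^2\qquad(v\in V_j).
\end{equation}

\subsection{Auxiliary lemmas}
For an affine function $A$ on $\R$, let $\|A\|=|A(0)|+|A'|$. This bounds both its slope and its absolute value on $[0,1]$.

By induction on the rank, we shall attach to each word $v$ of the diagram two affine functions $p_v,q_v$ and a number $g_v$. Suppose that this has been done in ranks less than $j$. For a context $\nu=(v,v')$ of height $\ell<j$ and a letter $a$ of depth $\ell$, put
\begin{equation}\label{eq:A}
A_\nu=q_v+p_{v'},\qquad F_{\nu,a}(t)=A_\nu(t)+\sigma_\ell\,(t-z_{\nu,a}).
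\end{equation}
Now take $v\in V_j$ of size $n$. For $0<i<n$, let $a$ be its $i$-th letter and let $\ell=D(a)<j$. As $\ell$ does not exceed the level of $a$, this letter stands between two $\ell$-constituents of $v$. They form a context $\nu$, and we call $J_{\nu,a}$ the \emph{lap of position $i$}. The \emph{equations of $v$}, in real unknowns $u_0,\dots,u_n$, are
\begin{equation}\label{eq:system}
\eps\,(u_{i-1}+u_{i+1})=F_{\nu,a}(u_i)\qquad(0<i<n),
\end{equation}
with $\nu$ and $a$ depending on $i$ as just described. The next lemma solves them and continues the induction.

\begin{lemma}\label{lem:solve}
Let $v\in V_j$ have size $n$.
\begin{enumerate}
\item For all real $u_0,u_n$, the equations of $v$ have a unique solution. There are affine functions $p_v,q_v$ and a number $g_v$ such that
\[
\eps u_1=p_v(u_0)+g_vu_n,\qquad \eps u_{n-1}=q_v(u_n)+g_vu_0.
\]
\item If $u_0,u_n\in[0,1]$, then $u_i$ lies in the lap of position $i$ for $0<i<n$.
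\item If $u_0$ and $u_n$ change by at most $\eta$, then every $u_i$ changes by at most $\eta$.
\item We have $0<g_v\le\eps^{n}\prod_{a\text{ in }v}(2/\sigma_{D(a)})\le\gamma_j^2$.
\item If $j\ge1$, and $v_1$ and $v_m$ are the first and last $(j-1)$-constituents of $v$, then $\|p_v-p_{v_1}\|\le2\gamma_{j-1}^2$ and $\|q_v-q_{v_m}\|\le2\gamma_{j-1}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In rank $0$ we have $n=1$ and there are no equations. We take $p_v=q_v=0$ and $g_v=\eps$.

Assume the lemma in ranks at most $j$. If $\nu'$ has height $\ell+1\le j$ and parent $\nu$, then (5) gives
\begin{equation}\label{eq:child}
\|A_{\nu'}-A_\nu\|\le4\gamma_\ell^2\le\gamma_\ell.
\end{equation}
Write $v\in V_{j+1}$ as in \eqref{eq:word}. Put $t_0=u_0$ and $t_m=u_n$, and let $t_i$ be the unknown at the position of $a_i$. Abbreviate $g_i=g_{v_i}$ and $\ell_i=D(a_i)\le j$. The equations of $v$ at the positions inside $v_i$ are exactly the equations of $v_i$. They determine the unknowns there from $t_{i-1}$ and $t_i$. By (1) for $v_i$ and $v_{i+1}$, the remaining equations become
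\begin{equation}\label{eq:reduced}
H_i(t_i)=g_it_{i-1}+g_{i+1}t_{i+1}\qquad(0<i<m),
\end{equation}
where
\[
H_i(t)=\sigma_{\ell_i}(t-z_{\nu_i,a_i})+A_{\nu_i}(t)-A_{(v_i,v_{i+1})}(t)
\]
and $\nu_i$ is the ancestor of height $\ell_i$ of the context $(v_i,v_{i+1})$, or that context itself if $\ell_i=j$. Summing \eqref{eq:child} and using (4), we find
\begin{equation}\label{eq:small}
\|A_{\nu_i}-A_{(v_i,v_{i+1})}\|\le2\gamma_{\ell_i},\qquad 0<g_i,g_{i+1}\le\gamma_{\ell_i}\le\sigma_{\ell_i}/16.
\end{equation}
The slope $d_i$ of $H_i$ therefore satisfies
\begin{equation}\label{eq:dominant}
d_i\ge\tfrac78\sigma_{\ell_i}\ge7(g_i+g_{i+1}).
\end{equation}

The matrix of \eqref{eq:reduced} in the unknowns $t_1,\dots,t_{m-1}$ is symmetric and tridiagonal, with diagonal entries $d_i$ and off-diagonal entries $-g_2,\dots,-g_{m-1}$. Its pivots are $e_1=d_1$ and $e_i=d_i-g_i^2/e_{i-1}$. By induction, $e_i\ge d_i-g_i\ge\sigma_{\ell_i}/2\ge g_{i+1}$. Its determinant $\Delta$ thus satisfies
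\begin{equation}\label{eq:det}
\Delta\ge\prod_{0<i<m}\frac{\sigma_{\ell_i}}2>0.
\end{equation}
So the solution exists, is unique, and is an affine function of $(t_0,t_m)$.

To prove (2), let $J_i=J_{\nu_i,a_i}$. At the endpoints of $J_i$, the first term of $H_i$ equals $\pm8\gamma_{\ell_i}$. By \eqref{eq:small}, $H_i(J_i)$ contains $[0,2\gamma_{\ell_i}]$. This interval contains the right side of \eqref{eq:reduced} whenever $t_{i-1},t_{i+1}\in[0,1]$. Hence, for $t_0,t_m\in[0,1]$, the map
\[
(t_i)_{0<i<m}\longmapsto\bigl(H_i^{-1}(g_it_{i-1}+g_{i+1}t_{i+1})\bigr)_{0<i<m}
\]
sends $\prod_iJ_i$ into itself. It has a fixed point there, which must be the solution. Applying (2) to the words $v_i$ gives (2) for $v$.

For the difference of two solutions of \eqref{eq:reduced}, inequality \eqref{eq:dominant} shows that each interior coordinate is, in absolute value, at most one seventh of the larger neighbouring coordinate. The maximum is therefore attained at $0$ or $m$. Applying (3) to the words $v_i$ gives (3) for $v$.

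By Cramer's rule there are affine functions $\alpha,\beta$ such that
\[
t_1=\alpha(t_0)+\frac{g_2\cdots g_m}{\Delta}\,t_m,\qquad t_{m-1}=\beta(t_m)+\frac{g_1\cdots g_{m-1}}{\Delta}\,t_0.
\]
Since $\eps u_1=p_{v_1}(t_0)+g_1t_1$ and $\eps u_{n-1}=q_{v_m}(t_m)+g_mt_{m-1}$, assertion (1) holds with
\[
p_v=p_{v_1}+g_1\alpha,\qquad q_v=q_{v_m}+g_m\beta,\qquad g_v=\frac{g_1\cdots g_m}{\Delta}.
\]
Assertion (4) follows from (4) for the $v_i$, together with \eqref{eq:det} and \eqref{eq:budget}. Finally, (2) with $t_m=0$ shows that $\alpha$ maps $[0,1]$ into itself, so $\|\alpha\|\le2$. In the same way $\|\beta\|\le2$. As $g_1,g_m\le\gamma_j^2$, this proves (5).
\end{proof}

The functions \eqref{eq:A} are now defined at all heights, and \eqref{eq:child} holds for all $\ell$. We glue them into a single function.

\begin{lemma}\label{lem:glue}
There are $C^\infty$ functions $G_j$, supported in a common compact subset of $(0,1)$, and constants $C_k$ such that
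\begin{equation}\label{eq:derivatives}
\sup|G_j^{(k)}|\le C_k\,\sigma_j\,\delta_{j+1}^{\,1-k}\qquad(j,k\ge0).
\end{equation}
Moreover, $G_0+\dots+G_{j-1}=A_\nu$ on $I_\nu$ for every context $\nu$ of height $j$, and $F=\sum_jG_j$ equals $F_{\nu,a}$ on every lap $J_{\nu,a}$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function with compact support in $(-1,1)$ that equals $1$ on $[-\frac12,\frac12]$. For an interval $I$ with midpoint $z$, put $\chi_I(t)=\chi((t-z)/|I|)$. Define
\[
G_j(t)=\sum_{\nu}\Bigl(\sum_{\nu'}\chi_{I_{\nu'}}(t)\,(A_{\nu'}-A_\nu)(t)+\sum_a\chi_{J_{\nu,a}}(t)\,\sigma_j\,(t-z_{\nu,a})\Bigr).
\]
Here $\nu$ runs over the contexts of height $j$, $\nu'$ over the children of $\nu$, and $a$ over the letters of depth $j$. The terms have disjoint supports. Each is a cutoff at scale $\delta_{j+1}$ times an affine function. By \eqref{eq:child}, that function is bounded by $\sigma_j\delta_{j+1}$ on the support, and its slope is bounded by $\sigma_j$. The Leibniz rule gives \eqref{eq:derivatives}. In particular, $\sum_jG_j$ converges uniformly.

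The identity on $I_\nu$ follows by telescoping, since $A_\nu=0$ at the root. On a lap $J_{\nu,a}$ with $\nu$ of height $j$, we have $G_j(t)=\sigma_j(t-z_{\nu,a})$. All later $G_i$ vanish there, because they are supported in the intervals $I_{\nu'}$ of height $j+1$. So $F=F_{\nu,a}$ on this lap. The same remark for $j=0$ gives the assertion about supports.
\end{proof}

\subsection{Main result}
Extend $F$ from $[0,1]$ to a $1$-periodic function, and define
\begin{equation}\label{eq:f}
f\colon\T^2\to\T^2,\qquad f(t,t')=\bigl(\eps^{-1}F(t)-t',\,t\bigr).
\end{equation}
This map preserves area, and its inverse is $(t,t')\mapsto(t',\eps^{-1}F(t')-t)$. Both maps are as smooth as $F$.

\begin{theorem}\label{thm:embed}
Every system coded by $\BV$ embeds in $f$.
\end{theorem}

\begin{proof}
Fix a coding of $(X,T)$ by $\BV$. For $x\in B_j$, let $\nu_j(x)$ be the context formed by the words of the two $j$-blocks adjacent to $x$. For $j\ge1$ its parent is $\nu_{j-1}(x)$. If $x$ has finite level and $s(x)$ has depth $\ell$, write $J(x)=J_{\nu_\ell(x),s(x)}$.

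Define $\varphi_j\colon X\to[0,1]$ as follows. For $x\in B_j$, let $\varphi_j(x)$ be the midpoint of $I_{\nu_j(x)}$. At the interior points of a $j$-block, let $\varphi_j$ be the solution of the equations of its word with these boundary values. The function $\varphi_j$ is locally constant. By Lemmas~\ref{lem:solve}(2) and~\ref{lem:glue},
\begin{equation}\label{eq:approx}
\varphi_j(x)\in J(x),\qquad\eps\bigl(\varphi_j(T^{-1}x)+\varphi_j(Tx)\bigr)=F(\varphi_j(x))\qquad\text{if }L(x)<j.
\end{equation}

Let $x\in B_j$ and $k=\lceil j/2\rceil$. Then $\varphi_j(x)$ lies in $I_{\nu_k(x)}$. So does $\varphi_{j+1}(x)$: this is clear if $x\in B_{j+1}$, and otherwise $\varphi_{j+1}(x)\in J(x)$ and $s(x)$ has depth at least $k$. Thus $|\varphi_{j+1}-\varphi_j|\le\delta_k$ on $B_j$. Inside each $j$-block the two functions solve the same equations, so Lemma~\ref{lem:solve}(3) extends this bound to all of $X$. Since $\sum_j\delta_{\lceil j/2\rceil}<\infty$, the $\varphi_j$ converge uniformly to a continuous function $\varphi$.

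We claim that
\begin{equation}\label{eq:exact}
\eps\bigl(\varphi(T^{-1}x)+\varphi(Tx)\bigr)=F(\varphi(x))\qquad(x\in X).
\end{equation}
At points of finite level this is the limit of \eqref{eq:approx}. If $L(x)=\infty$, then parts (1) and (4) of Lemma~\ref{lem:solve} give
\[
\bigl|\eps\bigl(\varphi_j(T^{-1}x)+\varphi_j(Tx)\bigr)-A_{\nu_j(x)}(\varphi_j(x))\bigr|\le2\gamma_j^2.
\]
By Lemma~\ref{lem:glue}, $A_{\nu_j(x)}(\varphi_j(x))=\sum_{i<j}G_i(\varphi_j(x))$, and this tends to $F(\varphi(x))$. The claim follows.

If $L(x)<\infty$, then $\varphi(x)\in J(x)$. If $L(x)=\infty$, then $\varphi(x)$ lies in every $I_{\nu_j(x)}$, and hence in no lap. So $\varphi(x)$ belongs to $(0,1)$ and determines $s(x)$.

Put $\Phi(x)=(\varphi(x),\varphi(T^{-1}x))\in\T^2$. By \eqref{eq:exact}, $f\circ\Phi=\Phi\circ T$. If $\Phi(x)=\Phi(y)$, then $\Phi(T^nx)=\Phi(T^ny)$ for all $n\in\Z$. Hence $s(T^nx)=s(T^ny)$ for all $n$, and $x=y$. Thus $\Phi$ is a continuous equivariant injection of the compact space $X$.
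\end{proof}

\section{Systems with a symbolic extension}\label{sec:ext}

\subsection{A diagram with short signals}
A symbolic extension tells us how to number the types: those with many lifts should come first.

\begin{proposition}\label{prop:ext}
There is a diagram $\BV$ with Property $(P_E)$, where $E=24h+55$, that codes every aperiodic zero-dimensional system having a symbolic extension of entropy at most $h$, and whose words satisfy
\begin{equation}\label{eq:depths}
\sum_{a\text{ in }v}4^{D(a)}\le10\,n(v).
\end{equation}
\end{proposition}

\begin{proof}
Let $\pi\colon Y\to X$ be such an extension, with $Y\subseteq\CA^\Z$. Then $(X,T)$ has entropy at most $h$, and we build a standard coding. Choose $\rho_k$ so that $y_{[-\rho_k,\rho_k]}$ determines the $\CP_k$-atom of $\pi(y)$, and put $M_k=(\#\CA)^{2\rho_k}$. In addition to \eqref{eq:names}, require that $4^{j_k}\ge2^k\log M_k$ for $k\ge1$, and that $Y$ has at most $2^{(h+1)n}$ words of each length $n\ge4^{j_1}$.

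Let $b$ be a $j_k$-block of length $n$, with $k\ge1$. Let $O(b)\ge1$ be the number of words $y_{[0,n)}$, where $y\in Y$ and $\pi(y)$ is the first point of a $j_k$-block of the same type as $b$. For $0$-blocks put $O(b)=2^{h+1}$.

Fix a coarse type of $j_k$-blocks. It determines the types of the $j_{k-1}$-blocks $b_1,\dots,b_m$ into which such a block splits. The words counted for the types with this coarse type all lie in one set of at most $\prod_iO(b_i)$ elements. For $k=1$ this is the choice of $j_1$, and for $k\ge2$ they are concatenations of words counted for the $b_i$. Each word is counted for at most $M_k$ of these types, since $y_{[-\rho_k,n+\rho_k)}$ determines the $\CP_k$-name. So the sum of $O$ over these types is at most $M_k\prod_iO(b_i)$. Number them in nonincreasing order of $O$. Then
\begin{equation}\label{eq:oracle}
\ind(b)\,O(b)\le M_k\prod_iO(b_i).
\end{equation}

Now fix a $j$-block of length $n$, with $j\ge1$. For $j_k<j$, let $S_k\ge0$ be the sum of $\log O(b)$ over the $j_k$-blocks inside it. Take logarithms in \eqref{eq:oracle}, and sum over these blocks and over all $k\ge1$ with $j_k<j$. We obtain
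\[
\sum_b\log\ind(b)\le\sum_k\bigl(n4^{-j_k}\log M_k+S_{k-1}-S_k\bigr)\le n+S_0=(h+2)n.
\]
Each index enters at most two signals, and $\log\langle p,q\rangle\le2\log p+2\log q$. The signals $w_1,\dots,w_{n-1}$ in the word of the block therefore satisfy
\begin{equation}\label{eq:signals}
\sum_i\log w_i\le4(h+2)n.
\end{equation}

Let $V_j$ be the set of words of all $j$-blocks of all systems coded in this way. These sets form a diagram. The number of lists of $n-1$ positive integers with product at most $Q$ is at most $Q^2(\sum_ww^{-2})^{n-1}\le Q^22^n$. By \eqref{eq:signals}, each pattern is shared by at most $2^{(8h+17)n}$ words of $V_j$, where $n\le3\cdot4^j$. Lemma~\ref{lem:patterns} now gives Property $(P_E)$.

Finally, let $a=(i,w)$ be a letter. Either $D(a)=\lceil i/2\rceil$, or $\log w>\kappa4^{D(a)-1}$. In both cases $4^{D(a)}\le2^{i+1}+(4/\kappa)\log w$. By Lemma~\ref{lem:patterns} and \eqref{eq:signals}, the sum in \eqref{eq:depths} is at most
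\[
n(v)\sum_{i\ge0}4^{-i}2^{i+1}+\frac{16(h+2)}{6(h+1)}\,n(v)\le10\,n(v).\qedhere
\]
\end{proof}

\subsection{Main result}

\begin{proof}[Proof of Theorem~\ref{thm:Cr}]
We may assume that $h$ and $r$ are integers. Take the diagram of Proposition~\ref{prop:ext} and put $\sigma_j=\delta_{j+1}^{\,r}$. Then $\lambda_j\le(16Er+1)4^j$. By \eqref{eq:depths}, the sequence is admissible with $K=10(16Er+1)$. For $k\le r$, estimate \eqref{eq:derivatives} gives $\sup|G_j^{(k)}|\le C_k\delta_{j+1}$, which is summable in $j$. So $F$ is $C^r$, and the map \eqref{eq:f} is an area-preserving $C^r$ diffeomorphism. Theorem~\ref{thm:embed} provides the embeddings.
\end{proof}

\section{Systems of finite entropy}\label{sec:ent}

\subsection{A diagram with sparse signals}
Without a symbolic extension we lose \eqref{eq:signals}. Each system still produces few words, but we need a bound for all systems together. We get it by waiting, before each new layer of signals, until the previous layers can be compressed.

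\begin{proposition}\label{prop:ent}
There is a constant $E$, depending only on $h$, with the following property. For every infinite set $\CN\subseteq\N$ there is a diagram $\BV$ with Property $(P_E)$ that codes every aperiodic zero-dimensional system of entropy at most $h$, and in which every nonblank letter has its level in $\CN$.
\end{proposition}

\begin{proof}
Put $\theta=3h+7$. A \emph{dictionary} is a pair $(m,W)$, where $W$ is a set of at most $2^{\theta4^m}$ words of rank $m$. There are countably many dictionaries, and we enumerate them once and for all. Let $U_j$ be the set of words $v$ of rank $j$ such that, for one of the first $j$ dictionaries $(m,W)$, we have $m\le j$, all $m$-constituents of $v$ lie in $W$, and all letters of level at least $m$ are blank. Such a word is determined by the dictionary, the pattern, and at most $3\cdot4^{j-m}$ constituents. Hence
\begin{equation}\label{eq:U}
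\#U_j\le j\,2^{4\cdot4^j}\,2^{3\theta4^j}\le2^{(3\theta+5)4^j}.
\end{equation}

Let $(X,T)$ be aperiodic and zero-dimensional, with entropy at most $h$. We build a standard coding, choosing the levels one at a time. Suppose that $j_0,\dots,j_k$ and the numberings of their types have been chosen, and let $m=j_k+1$. The words of the $m$-blocks are then already defined. By Lemmas~\ref{lem:patterns} and~\ref{lem:standard} and by \eqref{eq:names}, their number is at most $2^{4\cdot4^m}2^{3(h+1)4^m}=2^{\theta4^m}$. So they form a dictionary. Choose $j_{k+1}\in\CN$ with $j_{k+1}\ge m$, so large that \eqref{eq:names} holds and this dictionary is among the first $j_{k+1}$. Number the new types arbitrarily. Letters with level in $[m,j_{k+1})$ are blank, so the words of all $j_{k+1}$-blocks lie in $U_{j_{k+1}}$.

Let $V_j$ be the set of words of all $j$-blocks of all systems coded in this way. These sets form a diagram whose nonblank letters have their levels in $\CN$. It remains to count. A word of $V_j$ with only blank letters is determined by its pattern. For any other word, let $m<j$ be the largest level of a nonblank letter. In the coding that produced the word, $m=j_k$ for some $k\ge1$. All its $m$-constituents therefore lie in $U_m$. The word is determined by $m$, its pattern, at most $3\cdot4^{j-m}$ elements of $U_m$, and at most as many signals of level $m$. By \eqref{eq:U},
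\[
\#V_j\le(j+1)\,2^{4\cdot4^j}\,2^{3(3\theta+5+\kappa)4^j}.
\]
We can thus take $E=5+3(3\theta+5+\kappa)$, which does not depend on $\CN$.
\end{proof}

\subsection{Main results}

\begin{proof}[Proof of Theorem~\ref{thm:C1}]
We may assume that $h$ is an integer. Take $E$ from Proposition~\ref{prop:ent}, define $\delta_j$ by \eqref{eq:delta}, and put $\sigma_j=2^{-j}\omega(\delta_{j+1})$. Since $\omega(t)\ge t$ on $[0,1]$, we have $\lambda_j\le(16E+1)4^j$.

We claim that $\liminf_j4^{-j}\lambda_j=0$. Otherwise there is $\alpha>0$ such that $\omega(\delta_{j+1})\le\delta_{j+2}^{\,\alpha}$ for all large $j$. Then $\omega(t)\le t^\alpha$ for $\delta_{j+2}\le t\le\delta_{j+1}$, and $\omega$ is H\"older, contrary to the hypothesis.

Choose an infinite set $\CN$ with $\sum_{i\in\CN}4^{-i}\lambda_i<\infty$, and let $\BV$ be the corresponding diagram. A letter of level $i$ in this diagram has depth $\lceil i/2\rceil$ if $i\notin\CN$, and depth at most $i$ otherwise. By Lemma~\ref{lem:patterns}, every word $v$ of $\BV$ satisfies
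\[
\sum_{a\text{ in }v}\lambda_{D(a)}\le n(v)\Bigl(\sum_{i\ge0}4^{-i}\lambda_{\lceil i/2\rceil}+\sum_{i\in\CN}4^{-i}\lambda_i\Bigr).
\]
The first series converges because $\lambda_{\lceil i/2\rceil}=O(2^i)$. So $(\sigma_j)$ is admissible.

By \eqref{eq:derivatives}, $\sum_jG_j'$ converges uniformly, and with $C=\max(2C_1,C_2)$ we have
\[
|G_j'(t)-G_j'(t')|\le C\,2^{-j}\,\omega(\delta_{j+1})\min\Bigl(1,\frac{|t-t'|}{\delta_{j+1}}\Bigr)\le C\,2^{-j}\,\omega(|t-t'|).
\]
The last inequality holds because $\omega$ is increasing and concave. Summing over $j$ shows that $F$ is $C^{1,\omega}$. The result follows from Theorem~\ref{thm:embed}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
Finite entropy and the existence of a symbolic extension both pass to subsystems. The conditions are therefore necessary, by parts (1) and (2) of Theorem~\ref{thm:known}. They are sufficient by Theorems~\ref{thm:C1} and~\ref{thm:Cr}.
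\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
If $\omega$ is H\"older, apply Theorem~\ref{thm:known}(2). Suppose that it is not. The product of the system in Theorem~\ref{thm:known}(3) with the dyadic odometer is aperiodic and zero-dimensional, and it has finite entropy. It has no symbolic extension, because its first factor has none. By Theorem~\ref{thm:C1} it embeds in a $C^{1,\omega}$ diffeomorphism of $\T^2$, which then has no symbolic extension either.
\end{proof}

\subsection{Entropy structures of invariant sets}
The entropy structure of a system of finite entropy \cite{Dow} records the scales at which the entropy of each invariant measure appears. We consider it up to affine homeomorphism of the simplex of invariant measures, and we use two known facts. First, every system of finite entropy has the same entropy structure as some minimal Cantor system of finite entropy \cite{DS,Dow}. Second, the entropy structure determines whether a symbolic extension exists \cite{BD,Dow}.

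\begin{corollary}\label{cor:structure}
The entropy structure of every system of finite entropy occurs on a minimal Cantor set of a $C^1$ diffeomorphism of $\T^2$. For $1<r<\infty$, it occurs on a compact invariant set of a $C^r$ diffeomorphism of a compact surface if and only if the system has a symbolic extension. That set can again be chosen to be a minimal Cantor set.
\end{corollary}

\begin{proof}
Replace the system by a minimal Cantor system with the same entropy structure. This does not affect the existence of a symbolic extension, so Corollary~\ref{cor:char} gives the realizations. Necessity in the second assertion follows from Theorem~\ref{thm:known}(2) and the second fact above.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} S.~Aubry and G.~Abramovici, \emph{Chaotic trajectories in the standard map. The concept of anti-integrability}, Physica D 43 (1990), 199--219.

\bibitem{BC} M.~Benedicks and L.~Carleson, \emph{The dynamics of the H\'enon map}, Ann. of Math. 133 (1991), 73--169.

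\bibitem{BKO} J.~P.~Boro\'nski, J.~Kupka and P.~Oprocha, \emph{All minimal Cantor systems are slow}, arXiv:1902.10641.

\bibitem{Bo} M.~Boyle, \emph{Open problems in symbolic dynamics}, Contemp. Math. 469 (2008), 69--118.

\bibitem{BD} M.~Boyle and T.~Downarowicz, \emph{The entropy theory of symbolic extensions}, Invent. Math. 156 (2004), 119--161.

\bibitem{BFF} M.~Boyle, D.~Fiebig and U.~Fiebig, \emph{Residual entropy, conditional entropy and subshift covers}, Forum Math. 14 (2002), 713--757.

\bibitem{Bu11} D.~Burguet, \emph{$C^2$ surface diffeomorphisms have symbolic extensions}, Invent. Math. 186 (2011), 191--236.

\bibitem{Bu12} D.~Burguet, \emph{Symbolic extensions in intermediate smoothness on surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 337--362.

\bibitem{Bu17} D.~Burguet, \emph{Embedding asymptotically expansive systems}, arXiv:1504.06559.

\bibitem{BL} D.~Burguet and G.~Liao, \emph{Symbolic extensions for 3-dimensional diffeomorphisms}, J. Anal. Math. 145 (2021), 381--400.

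\bibitem{Buz} J.~Buzzi, \emph{Intrinsic ergodicity of smooth interval maps}, Israel J. Math. 100 (1997), 125--161.

\bibitem{CD} H.~Cheriyath and S.~Donoso, \emph{Asymptoticity, automorphism groups and strong orbit equivalence}, arXiv preprint, April 2025.

\bibitem{Dow} T.~Downarowicz, \emph{Entropy structure}, J. Anal. Math. 96 (2005), 57--116.

\bibitem{DN} T.~Downarowicz and S.~Newhouse, \emph{Symbolic extensions and smooth dynamical systems}, Invent. Math. 160 (2005), 453--499.

\bibitem{DS} T.~Downarowicz and J.~Serafin, \emph{Possible entropy functions}, Israel J. Math. 135 (2003), 221--250.

\bibitem{FS} J.~Fr\"ohlich and T.~Spencer, \emph{Absence of diffusion in the Anderson tight binding model for large disorder or low energy}, Comm. Math. Phys. 88 (1983), 151--184.

\bibitem{Hu} S.~Hurder, \emph{Lipschitz matchbox manifolds}, Adv. Stud. Pure Math. 72 (2017), 71--115.

\bibitem{KH} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

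\bibitem{Kr} W.~Krieger, \emph{On the subsystems of topological Markov chains}, Ergodic Theory Dynam. Systems 2 (1982), 195--202.

\bibitem{LT} W.~Lin and X.~Tian, \emph{Realizing prescribed entropy functions by smooth diffeomorphisms of closed manifolds of dimension at least three}, arXiv:2608.15825.

\bibitem{Mi} M.~Misiurewicz, \emph{Diffeomorphism without any measure with maximal entropy}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. 21 (1973), 903--910.

\end{thebibliography}

\end{document}
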